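\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\db}{\bar\partial}
\newcommand{\dA}{\,dA}
\newcommand{\calR}{\mathcal R}
\newcommand{\calT}{\mathcal T}
\DeclareMathOperator{\dist}{dist}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}

\begin{document}

\title[Asymptotic functions]
{A negative answer to Hayman's problem on asymptotic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\rho>1/2$, there is an entire function of order $\rho$ with
infinitely many asymptotic functions of order less than $1/2$. This
answers Problem~2.3 of Hayman's collection. The
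Denjoy--Carleman--Ahlfors bound does hold for asymptotic functions of
order at most $1/3$, and this constant is best possible. For disjoint
asymptotic paths we find all possible sequences of orders.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

For an entire function $f$, let $M(r,f)$ be its maximum modulus on
$|z|=r$, and let $\lambda(f)$ be its lower order. Polynomials have order
zero. An entire function $a$ is an \emph{asymptotic function} of $f$ if
$f(z)-a(z)\to0$ along some path tending to infinity. The constant
asymptotic functions are the finite asymptotic values. By the
Denjoy--Carleman--Ahlfors theorem \cite{Ahl29}, a nonconstant $f$ has at
most $2\lambda(f)$ of them.

Any extension of this theorem must restrict the growth of $a$. Indeed,
all the functions $c\sin\sqrt z/\sqrt z$, which have order $1/2$ for
$c\ne0$, are asymptotic functions of $e^{-z}$ along the positive axis.
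Below order $1/2$, Wiman's theorem shows that a path carries at most one
asymptotic function. This leads to the following question from Hayman's
collection \cite[Problem~2.3]{HL19}.

\begin{prob}\label{prob:main}
Does an entire function of order $\rho\ge1/2$ have at most $2\rho$
distinct asymptotic functions of order less than $1/2$?
\end{prob}

Denjoy \cite{Den56} obtained the bound $2\rho$ when the paths are rays
and the asymptotic functions have order less than $1/(2+\rho^{-1})$. For
arbitrary paths, Somorjai \cite{Som80} proved it for orders less than
$1/30$, and Fenton \cite{Fen83} for orders less than $1/4$. To our
knowledge, Fenton's constant has not been improved.

Hinkkanen and Rossi \cite{HR95} and Hinkkanen, Miles, and Rossi
\cite{HMR21} gave positive answers under additional hypotheses on the
paths or on $f$. The latter paper states the problem in a wider form,
which allows all $a$ with $\log^+M(r,a)=o(r^{1/2})$.

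We show that the answer to Problem~\ref{prob:main} is negative, and that
no finite bound can replace $2\rho$.

\begin{thm}\label{thm:main}
For each $\rho>1/2$, there is an entire function $f$ with
\begin{equation}\label{eq:growth}
 \log M(r,f)\sim r^\rho\qquad(r\to\infty)
\end{equation}
which has infinitely many asymptotic functions of order less than $1/2$.
There is also an entire function satisfying \eqref{eq:growth} which has
a continuum of asymptotic functions $a$ with
$\log^+M(r,a)=o(r^{1/2})$.
\end{thm}

The second theorem identifies the constant that should replace $1/2$ in
the problem. It makes no assumption on the paths.

\begin{thm}\label{thm:third}
Let $1/3\le\sigma<1/2$. If an entire function $f$ has $n\ge2$ distinct
asymptotic functions of order at most $\sigma$, then
\begin{equation}\label{eq:third}
 \frac1{\lambda(f)}\le2-\frac{2(n-1)}n\left(\frac1\sigma-2\right).
\end{equation}
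In particular, $\lambda(f)\ge n/2$ when the orders are at most $1/3$.
For $n=2$, equality in \eqref{eq:third} is attained for every $\sigma$.
Hence the conclusion $\lambda(f)\ge n/2$ fails for every $\sigma>1/3$.
\end{thm}

For example, an entire function of order $2/3$ can have two asymptotic
functions of order $2/5$. When the paths are disjoint, we can say
exactly which orders occur. We use the convention $1/0=\infty$.

\begin{thm}\label{thm:exact}
Let $1/2\le\rho<\infty$, and let $0\le\sigma_1\le\sigma_2\le\cdots$ be a
finite or infinite sequence of numbers less than $1/2$. The following
are equivalent.
\begin{enumerate}
\item Some entire function of lower order at most $\rho$ has distinct
asymptotic functions of orders $\sigma_1,\sigma_2,\ldots$ along pairwise
disjoint paths.
\item Some entire function satisfying \eqref{eq:growth} has distinct
asymptotic functions of orders $\sigma_1,\sigma_2,\ldots$ along distinct
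rays $\arg z=\mathrm{const}$.
\item We have
\begin{equation}\label{eq:exact}
 \frac1\rho+\sum_{j\ge2}
 \min\left\{\frac1\rho,\ \frac1{\sigma_j}-2\right\}\le2.
\end{equation}
\end{enumerate}
\end{thm}

The minimum in \eqref{eq:exact} equals $1/\rho$ precisely when
$\sigma_j\le1/(2+\rho^{-1})$, which explains Denjoy's restriction. We
have not determined whether \eqref{eq:exact} remains necessary for three
or more paths that are allowed to intersect. For such paths we prove
only \eqref{eq:third}.

\medskip
\noindent\textbf{Sketch of the construction.}
The construction resembles the counterexample of Eremenko and Zhang \cite{EZ26}
to a conjecture of Fuchs. There, as here, the obstacle is that an entire
function of order less than $1/2$ is large on whole circles. They lower
a self-similar potential of such an order on an open set meeting every
circle, at the expense of the Riesz mass on the boundary of that set.
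They then join local models into one entire function by a weighted
$\db$ estimate.

We start from the potential
$r^\sigma\cos\sigma(\theta-\pi)$, $0\le\theta\le2\pi$, whose Riesz mass
lies on the positive axis. Spending all this mass on one side of the
axis means continuing the potential harmonically from the other side.
The continuation reaches zero after the angle $\pi/(2\sigma)-\pi$, which
is small when $\sigma$ is close to $1/2$. Either side can be used. Thus
an entire function $b$ of order $\sigma$ splits near the axis into two
terms, each negligible on one side of a sector of opening
$\pi/\sigma-2\pi$. Either term passes from $0$ to $b$ across this
sector, and it grows no faster than $b$. We place many such sectors in
the region where a homogeneous potential of order $\rho$ is constant,
and join the models by a weighted $\db$ estimate, as in \cite{EZ26}. The removable Cantor set of \cite{EZ26} is
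not needed, since a sector already meets every circle.

The function $b$ is essentially a Mittag-Leffler function, and
approximation in a sector with control of growth goes back to Keldysh.
Our lower bounds use Carleman's method on a domain that winds more than
once around the origin. Its opening, $2\pi$ plus the angle between two
paths, is already reflected in the constants of Denjoy and Fenton, and
we claim no priority for that idea.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:prelim} collects the classical estimates that we use.
Section~\ref{sec:split} gives the splitting, and
Section~\ref{sec:entire} builds the examples.
Section~\ref{sec:opening} estimates the angle between two asymptotic
paths. Section~\ref{sec:lower} deduces the lower bounds for
$\lambda(f)$.

\section{Conventions and elementary lemmas}\label{sec:prelim}

Area measure is denoted by $dA$, and $C$ stands for positive constants
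whose value may vary. For a function $v\ge0$, we write $M(r,v)$ for its
maximum on $|z|=r$. The \emph{mean opening} of a measurable set $E$ is
\[
 \Theta(R,E)=\frac1{\log R}\int_{E\cap\{1<|z|<R\}}\frac{dA}{|z|^2},
 \qquad R>1.
\]
Thus $\Theta(R,\C)=2\pi$. A function $g$ is \emph{$\tau$-bounded} on $E$
if $\log|g(z)|\le C(1+|z|^\tau)$ for $z\in E$.

Polygonal paths are always locally finite. A \emph{cut} is a simple
polygonal path from $0$ to $\infty$. The \emph{tail} of a path, relative
to a large circle $|z|=r_0$, is its part after the last visit to that
circle. Every asymptotic path can be replaced by a cut: approximate it
by a polygonal path, join it to $0$, and erase loops. Finitely many
disjoint asymptotic paths can be replaced by cuts that meet only at $0$:
take disjoint simple polygonal approximations and join their tails
radially to $0$.

Two disjoint simple polygonal tails divide $\{|z|>r_0\}$ into two Jordan
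domains on the sphere. The Schoenflies theorem gives the following fact.
\begin{itemize}
\item[(J)] If $V$ is one of these domains, or its closure in $\C$, and
$E$ is bounded, then all points of $V$ of sufficiently large modulus lie
in one path component of $V\setminus E$.
\end{itemize}

Call $v$ \emph{admissible} in $|z|\le R$ if it is nonnegative and
continuous there, is subharmonic in $|z|<R$, and has a zero on every
circle $|z|=t$, $0<t<R$. Let $\theta(t)$ be the angular measure of
$\{v>0\}$ on $|z|=t$. The Carleman--Tsuji estimate of harmonic measure
\cite[Theorem~III.67]{Tsu59} gives, with an absolute constant $C_0$,
\begin{equation}\label{eq:tsuji}
 M(r,v)\le C_0M(R,v)
 \exp\left(-\pi\int_{2r}^{R/2}\frac{dt}{t\,\theta(t)}\right),
 \qquad 0<r<R/4.
\end{equation}

\begin{lem}\label{lem:carleman}
\begin{enumerate}
\item If $v$ is admissible in every disk $|z|\le R$ and
$M(R,v)=o(R^{1/2})$, then $v\equiv0$.
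\item Let $\mu>0$, let $R\to\infty$ along a sequence, and let $v_R$ be
admissible in $|z|\le R$. Suppose that
\[
 M(R,v_R)\le R^{\mu+o(1)},\qquad
 \liminf M(R^\eta,v_R)>0\quad\text{for each }\eta\in(0,1).
\]
Then $\liminf\Theta(R,\{v_R>0\})\ge\pi/\mu$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\theta\le2\pi$, \eqref{eq:tsuji} gives
$M(r,v)\le2C_0(r/R)^{1/2}M(R,v)$, and (i) follows. For (ii), take
$r=R^\eta$ in \eqref{eq:tsuji}. By the Cauchy--Schwarz inequality,
\[
 (\mu+o(1))\log R\ge\pi\int_{2R^\eta}^{R/2}\frac{dt}{t\,\theta(t)}
 \ge\frac{\pi\bigl((1-\eta)\log R-\log4\bigr)^2}
         {\Theta(R,\{v_R>0\})\log R}.
\]
Let $R\to\infty$ and then $\eta\to0$.
\end{proof}

Part (i), applied to $\log^+|g/C|$, contains Wiman's theorem: an entire
function $g$ of order less than $1/2$ that is bounded on a cut is
constant.

\begin{lem}\label{lem:majorant}
Let $\gamma$ be a cut and let $0<\tau<1/2$.
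\begin{enumerate}
\item There is a harmonic function $H$ in $\C\setminus\gamma$ with
\[
 1+|z|^\tau\le H(z)\le C(1+|z|^\tau).
\]
\item Let $D\subset\C\setminus\gamma$ be open. If an entire function $g$
is $\tau$-bounded on $\partial D$ and $\tau'$-bounded on $D$ for some
$\tau'<1/2$, then $g$ is $\tau$-bounded on $D$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $H_R$ solve the Dirichlet problem in $\{|z|<R\}\setminus\gamma$ with
boundary values $|z|^\tau$. Since $|z|^\t\tau$ is subharmonic, $H_R\ge|z|^\tau$ and $H_R$ increases with $R$. By
Beurling's estimate \cite[Ch.~III, \S9]{GM05}, the boundary points of
modulus at least $t$ have harmonic measure at most $C(|z|/t)^{1/2}$ at
$z$. Hence
\[
 H_R(z)\le|z|^\tau+C|z|^{1/2}\int_{|z|}^\infty t^{\tau-3/2}\,dt
 \le C|z|^\tau .
\]
The function $H=1+\lim H_R$ proves (i).

For (ii), choose $A>0$ with $\log|g|<A(1+|z|^\tau)$ on $\partial D$. Put
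$v=(\log|g|-AH)^+$ in $D$ and $v=0$ elsewhere. Then $v$ vanishes near
$\partial D$ and on $\gamma$, so it is admissible. By
Lemma~\ref{lem:carleman}(i), $v\equiv0$.
\end{proof}

The last lemma converts a smooth model into an entire function, in the
manner of \cite[Section~6]{EZ26}. It rests on H\"ormander's theorem
\cite[Theorem~4.4.2]{Hor90}: if $v\not\equiv-\infty$ is subharmonic in
$\C$ and $\int|\beta|^2e^{-2v}\dA<\infty$, then $\db h=\beta$ has a
solution with $\int|h|^2e^{-2v}(1+|z|^2)^{-2}\dA<\infty$.

\begin{lem}\label{lem:dbar}
Let $\rho>0$, and let $U$ be a subharmonic function in $\C$ that is
Lipschitz on the unit circle and satisfies $U(tz)=t^\rho U(z)$ for
$t>0$. If $F_0$ is smooth and $|\db F_0|\le Ce^U$, then there is an
entire function $F$ with
\[
 |F(z)-F_0(z)|\le C(1+|z|)^{\rho+4}e^{U(z)},\qquad z\in\C.
\]
\end{lem}

\begin{proof}
Apply H\"ormander's theorem with $\beta=\db F_0$ and
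$v=U+\log(1+|z|^2)$. Then $F=F_0-h$ is entire, and
\[
 \int_\C|h|^2e^{-2U}(1+|z|^2)^{-4}\dA<\infty.
\]
Let $B$ be the disk with center $z$ and radius $s=(1+|z|)^{-\rho}$. The
oscillation of $U$ on $B$ is bounded independently of $z$. Subtracting
from $h$ the Cauchy transform of $\beta\mathbf 1_B$ leaves a function
holomorphic in $B$. The mean-value property therefore gives
\[
 |h(z)|\le Cs^{-1}\|h\|_{L^2(B)}+Cs\sup_B|\beta|
 \le C(1+|z|)^{\rho+4}e^{U(z)}.\qedhere
\]
\end{proof}

\section{Splitting a function of small order}\label{sec:split}

In this section and the next, we fix $\rho\ge1/2$, an integer
$N\ge\rho+4$, and a smooth function $\chi:[0,\infty)\to[0,1]$ with
$\chi(r)=0$ for $r\le1$ and $\chi(r)=1$ for $r\ge2$.

Let $I\subset\R$ be an open interval with length $\ell$ and midpoint
$\varphi$. Put $\mu=\pi/\ell$ and
\[
 e_I(r,\theta)=\exp\bigl(r^\mu e^{i\mu(\theta-\varphi)}\bigr),
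 \qquad r>0,\quad\theta\in\R.
\]
This is a holomorphic function of $\log r+i\theta$, and
$\log|e_I|=r^\mu\cos\mu(\theta-\varphi)$. In particular,
\begin{equation}\label{eq:small}
 |e_I(r,\theta)|\le1\qquad
 \text{if }\theta\notin I\text{ and }\dist(\theta,I)\le\ell.
\end{equation}

\begin{lem}\label{lem:wrap}
There is a smooth function $E_I$ on $\C$ such that $\db E_I$ is bounded
and, uniformly in $\theta$,
\begin{equation}\label{eq:wrap}
 E_I(re^{i\theta})=
 \sum_{k\in\Z:\ \theta+2\pi k\in I}e_I(r,\theta+2\pi k)+O(1).
\end{equation}
\end{lem}

\begin{proof}
Choose a smooth $\psi:\R\to[0,1]$ that equals $1$ on $I$ and is
supported in the $\ell$-neighborhood of $I$. Set
\[
 E_I(re^{i\theta})=\chi(r)\sum_{k\in\Z}
 \psi(\theta+2\pi k)\,e_I(r,\theta+2\pi k).
\]
The number of nonzero terms is bounded, so \eqref{eq:small} gives
\eqref{eq:wrap}. For $r\ge2$, only derivatives of $\psi$ contribute to
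$\db E_I$. They vanish on $I$, and \eqref{eq:small} bounds the remaining
terms.
\end{proof}

If $2\pi<\ell<4\pi$, the sum in \eqref{eq:wrap} has two terms in a
sector of opening $\ell-2\pi$ and one term elsewhere. This is the
splitting described in the introduction.

\begin{lem}\label{lem:split}
Let $0<\alpha<\beta\le2\pi$ and $I=(\alpha,\beta+2\pi)$. There is an
entire function $b$ of order
\[
 \sigma=\frac\pi{2\pi+\beta-\alpha}<\frac12
\]
and a constant $C_I$ such that, for $r\ge1$,
\begin{alignat}{2}
 |e_I(r,t)|&\le1 &\qquad&(0\le t\le\alpha),\label{eq:left}\\
 |e_I(r,t)-b(re^{it})|&\le C_Ir^N &&(\beta\le t\le2\pi).\label{eq:right}
\end{alignat}
\end{lem}

\begin{proof}
Inequality \eqref{eq:left} is a case of \eqref{eq:small}.
Lemma~\ref{lem:dbar}, with $U=0$ and $F_0=E_I$, gives an entire function
$b=E_I+O((1+|z|)^N)$. If $\beta\le t\le2\pi$, then $t\in I$ and
$t\pm2\pi\notin I$, so \eqref{eq:wrap} implies \eqref{eq:right}. By
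\eqref{eq:wrap}, the order of $b$ is at most $\sigma$. At the midpoint
$\varphi$ of $I$ the sum again has one term, and
$b(re^{i\varphi})=\exp(r^\sigma)+O(r^N)$. Thus the order equals
$\sigma$.
\end{proof}

\section{From a homogeneous potential to the examples}\label{sec:entire}

Let $p$ be an integer with $1\le p\le2\rho$, and put
$\theta_j=j\pi/\rho$ for $1\le j\le p$. Let $(\alpha_k,\beta_k)$,
indexed by $k>p$, be pairwise disjoint intervals in $[\theta_p,2\pi]$.
This family may be empty, finite, or infinite. Put
\[
 K=[\theta_p,2\pi]\setminus\bigcup_k(\alpha_k,\beta_k),
 \qquad I_k=(\alpha_k,\beta_k+2\pi).
\]
Let $b_k$ be the function that Lemma~\ref{lem:split} associates with
$I_k$. Since its order is less than $1/2$, we can choose
$\varepsilon_k>0$ so that
\begin{equation}\label{eq:eps}
 \varepsilon_k(1+C_{I_k})\le2^{-k},\qquad
 \varepsilon_kM(r,b_k)\le2^{-k}\exp(r^{1/2}/k)\quad(r\ge0).
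\end{equation}

\begin{prop}\label{prop:glue}
Let $A_1,\ldots,A_p$ be entire functions of order less than $1/2$, and
let $0<c_k\le\varepsilon_k$. For $t\in K$, the function
\[
 A^t=A_p+\sum_{k:\ \beta_k\le t}c_kb_k
\]
is entire and satisfies $\log^+M(r,A^t)=o(r^{1/2})$. There is an entire
function $F$ with $\log M(r,F)\sim r^\rho$ such that, as $r\to\infty$,
\begin{equation}\label{eq:rays}
 \begin{aligned}
 (F-A_j)(re^{i\theta_j})&=O(r^N)&&(1\le j\le p),\\
 (F-A^t)(re^{it})&=O(r^N)&&(t\in K).
 \end{aligned}
\end{equation}
\end{prop}

\begin{proof}
By \eqref{eq:eps}, the terms of $A^t$ with $k\ge k_0$ contribute at most
$\exp(r^{1/2}/k_0)$. The other terms form a function of order less than
$1/2$. Since $k_0$ is arbitrary, the first assertion follows.

\medskip
\noindent\textbf{The potential.}
Define
\[
 U(re^{i\theta})=
 \begin{cases}
 \frac12r^\rho|\sin\rho\theta|,&0\le\theta\le\theta_p,\\
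 0,&\theta_p\le\theta\le2\pi.
 \end{cases}
\]
This function is continuous, nonnegative, and harmonic where it is
positive, so it is subharmonic. It vanishes in the directions belonging
to the sets
\[
 J_j=\{\theta_j\}\quad(j<p),\qquad J_p=[\theta_p,2\pi].
\]
Modulo $2\pi$, consecutive sets $J_j$ are separated by arcs of length
$\pi/\rho$.

\medskip
\noindent\textbf{The local models.}
For $j<p$, put $g_j(r,\theta)=A_j(re^{i\theta})$. For $r\ge1$, put
\[
 g_p(r,\theta)=A_p(re^{i\theta})+\sum_kc_ke_{I_k}(r,\theta).
\]
The series converges locally uniformly and has modulus at most
$\exp(r^{1/2})$. If it is nonempty, then $\theta_p<2\pi$, and so
$\rho>1/2$. In every case,
\begin{equation}\label{eq:models}
 \log^+|g_j(r,\theta)|=o(r^\rho)\qquad\text{uniformly in }\theta.
\end{equation}
If $t\in K$, then each $k$ satisfies either $t\le\alpha_k$ or
$\beta_k\le t$. Hence \eqref{eq:left}, \eqref{eq:right}, and
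\eqref{eq:eps} give
\begin{equation}\label{eq:model-rays}
 |g_p(r,t)-A^t(re^{it})|\le r^N\qquad(r\ge1,\ t\in K).
\end{equation}

\medskip
\noindent\textbf{Gluing.}
Choose smooth functions $\psi_j:\R\to[0,1]$ such that $\psi_j=1$ within
distance $\pi/(4\rho)$ of $J_j$ and $\psi_j=0$ at distances at least
$\pi/(3\rho)$. Let $I_0=(0,\pi/\rho)$. For
$\pi/(2\rho)\le\theta<2\pi+\pi/(2\rho)$, define
\[
 F_0(re^{i\theta})=E_{I_0}(re^{i\theta})
 +\chi(r)\sum_{j=1}^p\psi_j(\theta)g_j(r,\theta).
\]
The sum vanishes near both ends of this range of $\theta$, so $F_0$ is
smooth in $\C$. Wherever $\psi_j'\ne0$, we have $U\ge r^\rho/4$. By
\eqref{eq:models} and Lemma~\ref{lem:wrap}, $|\db F_0|\le Ce^U$.
Lemma~\ref{lem:dbar} now gives an entire function $F$ with
\begin{equation}\label{eq:error}
 |F-F_0|\le C(1+|z|)^Ne^U.
\end{equation}

In the directions belonging to $J_j$, we have $U=0$, $E_{I_0}=O(1)$, and
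$F_0=g_j+O(1)$. Thus \eqref{eq:model-rays} and \eqref{eq:error} prove
\eqref{eq:rays}. Finally, $|E_{I_0}|\le\exp(r^\rho)+O(1)$, with
$E_{I_0}=\exp(r^\rho)+O(1)$ on the ray $\theta=\pi/(2\rho)$. By
\eqref{eq:models} and \eqref{eq:error}, $F-E_{I_0}$ is
$o(\exp(r^\rho))$. Hence $\log M(r,F)\sim r^\rho$.
\end{proof}

To remove the polynomial errors, for an entire function
$g(z)=\sum_{m\ge0}u_mz^m$ we put
\[
 \calT g(z)=\sum_{m>N}u_mz^{m-N-1}.
\]
The operator $\calT$ is linear and continuous for locally uniform
convergence. It preserves order and transcendence, and it changes
$\log^+M(r,g)$ by $O(\log r)$. If $g=O(r^N)$ on a ray, then
$\calT g=O(1/r)$ on that ray. Therefore $f=\calT F$ satisfies
\eqref{eq:growth} and has the asymptotic functions $\calT A_j$ and
$\calT A^t$ along the rays in \eqref{eq:rays}.

\begin{proof}[Proof of \textup{(iii)$\Rightarrow$(ii)} in
Theorem~\ref{thm:exact}]
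Let $p$ be the last index $j$ such that $j=1$ or
$1/\sigma_j-2\ge1/\rho$. It is finite by \eqref{eq:exact}, and that
inequality becomes
\[
 \frac{p\pi}\rho+\sum_{k>p}\left(\frac\pi{\sigma_k}-2\pi\right)\le2\pi.
\]
We can thus place consecutive intervals $(\alpha_k,\beta_k)$ of lengths
$\pi/\sigma_k-2\pi$ in $[\theta_p,2\pi]$, starting at $\theta_p$. Then
$b_k$ has order $\sigma_k$ for $k>p$. For $k\le p$, let $b_k$ be any
transcendental entire function of order $\sigma_k$.

Put $A_0=0$ and $A_k=A_{k-1}+c_kb_k$, choosing $c_k>0$ recursively. At
most one value of $c_k$ makes the order of $A_k$ less than $\sigma_k$.
For each $j<k$, at most one value makes $A_k-A_j$ a polynomial. We avoid
these values, and take $c_k\le\varepsilon_k$ when $k>p$. For $k>p$ we
have $\beta_k\in K$ and $A^{\beta_k}=A_k$. By
Proposition~\ref{prop:glue}, the distinct functions $\calT A_k$, of
orders $\sigma_k$, are asymptotic functions of $\calT F$ along distinct
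rays.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\rho>1/2$. Choose $\sigma_j\uparrow1/2$ so rapidly that
\[
 \sum_{j\ge2}\left(\frac1{\sigma_j}-2\right)\le2-\frac1\rho.
\]
Then \eqref{eq:exact} holds, and the first assertion follows.

For the second, take $p=1$ and $A_1=0$, and let $K$ be a Cantor set with
extreme points $\pi/\rho$ and $2\pi$. Choose $0<c_k\le\varepsilon_k$
recursively so that
\[
 c_{k+1}M(1,\calT b_{k+1})\le\tfrac13c_kM(1,\calT b_k).
\]
For $s<t$ in $K$, the sum
\[
 \calT A^t-\calT A^s=\sum_{k:\ s<\beta_k\le t}c_k\calT b_k
\]
is nonempty. The maximum modulus of its first term on $|z|=1$ exceeds
the sum of those of the other terms. Hence the asymptotic functions
$\calT A^t$, $t\in K$, are distinct.
\end{proof}

\section{The opening between two asymptotic paths}\label{sec:opening}

From now on, $f$ is an entire function with $\lambda(f)\le\rho$, where
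$1/2\le\rho<\infty$. Fix a sequence $\calR$ of radii tending to infinity
such that
\begin{equation}\label{eq:radii}
 \log^+M(16R,f)\le R^{\rho+o(1)}\qquad(R\in\calR),
\end{equation}
and write
\[
 \Theta(E)=\liminf_{R\to\infty,\ R\in\calR}\Theta(R,E).
\]

Asymptotic paths for different functions may intersect at arbitrarily
distant points. Branches of the square root let us describe the region
between them in that case too.

\begin{prop}\label{prop:opening}
Let $a_1\ne a_2$ be asymptotic functions of $f$ along cuts
$\gamma_1,\gamma_2$, and let their orders be less than $\tau<1/2$. Let
$s_j$ be a branch of $\sqrt z$ in $\C\setminus\gamma_j$, and put
\[
 D=\{z\notin\gamma_1\cup\gamma_2:s_1(z)\ne s_2(z)\}.
\]
If $f$ is $\tau$-bounded on $D$, then $\Theta(D)\ge\pi/\tau-2\pi$.
\end{prop}

\begin{proof}
Write $a=a_2-a_1$ and $g_j=f-a_j$.

\medskip
\noindent\textbf{The difference is transcendental.}
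Suppose that $a$ is a polynomial. Then $|a|$ is bounded below near
infinity, while both $g_j$ are small at distant common points of the
cuts. So $\gamma_1\cap\gamma_2$ is bounded. Take disjoint tails relative
to a circle that encloses the zeros of $a$. By (J), $s_1/s_2$ is
constant near infinity in each of the two resulting domains. It changes
sign across $\gamma_1$, so $D$ contains all distant points of one of
them, say $V$.

The function $g_1/a$ is holomorphic and $\tau$-bounded on $\overline V$,
and it is bounded on $\partial V$. Lemma~\ref{lem:carleman}(i), applied
to $\log^+|g_1/(Ca)|$ extended by zero outside $V$, shows that it is
bounded in $V$. It tends to $0$ along $\gamma_1$ and to $1$ along
$\gamma_2$. This contradicts Lindel\"of's theorem that a bounded
holomorphic function has equal limits along the two sides. Thus $a$ is
transcendental.

\medskip
\noindent\textbf{Passing to the plane of $w=\sqrt z$.}
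Choose $L>\sup_{\gamma_j}|g_j|$ for $j=1,2$. Let $\kappa:\C\to\C$ be
smooth, with $\kappa(\xi)=0$ for $|\xi|\le L$ and $\kappa(\xi)=\xi$ for
$|\xi|\ge2L$. Put $S_j=s_j(\C\setminus\gamma_j)$, $S=S_1\cup S_2$, and
\[
 \Phi(w)=\mathbf 1_{S_1}(w)\,\kappa(g_1(w^2))
        -\mathbf 1_{S_2}(w)\,\kappa(g_2(w^2)).
\]
The $j$th term vanishes near $\partial S_j$, so $\Phi$ is smooth. It
vanishes outside $S$, and
\begin{equation}\label{eq:even}
 \Phi(w)+\Phi(-w)=\kappa(g_1(w^2))-\kappa(g_2(w^2))=a(w^2)+O(1).
\end{equation}
On $S_1\cap S_2$, we have $\Phi(w)=a(w^2)+O(1)$. If $w$ belongs to just
one of $S_1,S_2$, then $w^2\in D\cup\gamma_1\cup\gamma_2$, where $f$ is
$\tau$-bounded. Consequently,
\begin{equation}\label{eq:Phi-upper}
 \log^+|\Phi(w)|\le C(1+|w|^{2\tau}),\qquad w\in\C.
\end{equation}

A point $z\notin\gamma_1\cup\gamma_2$ has two square roots in $S$ if
$z\in D$, and one otherwise. With $P=\sqrt R$, a change of variables
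gives
\begin{equation}\label{eq:S-opening}
 \Theta(P,S)=\pi+\tfrac12\Theta(R,D).
\end{equation}
A point of $\gamma_1$ has at most one square root in $S$. Hence every
circle centered at $0$ contains a point outside $S$.

\medskip
\noindent\textbf{The holomorphic correction.}
Let $R\in\calR$ be large. Put $\beta=\db\Phi$ in $|w|<2P$ and $\beta=0$
elsewhere. The function $\db\kappa$ is bounded and vanishes for
$|\xi|>2L$, and $w\mapsto w^2$ is injective on $S_j$. Therefore
\[
 \|\beta\|_2^2\le C\sum_{j=1}^2\int_{|z|<4R}
 \frac{|g_j'|^2}{(1+|g_j|^2)^2}\dA
 \le C\sum_{j=1}^2\bigl(1+\log^+M(16R,g_j)\bigr)\le R^{\rho+1}.
\]
The second inequality is the Ahlfors--Shimizu formula
\cite[\S1.5]{Hay64}, and the third follows from \eqref{eq:radii}. By
Cauchy's estimate and \eqref{eq:radii}, we also have
$\|\beta\|_\infty\le1/s$, where $s=\exp(-R^{\rho+1})$. Define
\[
 h(w)=\frac1\pi\int_\C\frac{\beta(\xi)}{w-\xi}\dA(\xi).
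\]
Splitting the integral at $|w-\xi|=s$, we obtain, for $|w|<2P$,
\[
 |h(w)|\le2s\|\beta\|_\infty
 +C\|\beta\|_2\left(\log\frac{4P}s\right)^{1/2}\le R^{\rho+2}.
\]

The function $\Phi-h$ is holomorphic in $|w|<2P$. Thus
\[
 v_P=\log^+\frac{|\Phi-h|}{R^{\rho+2}}
\]
vanishes outside $S$ and is admissible in $|w|\le P$. By
\eqref{eq:Phi-upper}, $M(P,v_P)\le CP^{2\tau}$. For fixed
$\eta\in(0,1)$, the quantity $M(R^\eta,a)$ grows faster than every power
of $R$, because $a$ is transcendental. So \eqref{eq:even} gives
$M(P^\eta,v_P)\ge1$ for large $R$. Lemma~\ref{lem:carleman}(ii) and
\eqref{eq:S-opening} now yield
\[
 \pi+\tfrac12\Theta(D)\ge\frac\pi{2\tau}.\qedhere
\]
\end{proof}

\section{From openings to the lower order}\label{sec:lower}

Let $a_1,\ldots,a_n$, $n\ge2$, be distinct asymptotic functions of $f$
of order less than $1/2$, along cuts $\gamma_1,\ldots,\gamma_n$. We
first locate the regions in which $f$ grows much faster than these
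functions.

\begin{lem}\label{lem:tracts}
Let $\tau<1/2$ exceed the orders of $a_1,\ldots,a_n$. There are pairwise
disjoint domains $T_1,\ldots,T_q$, with $1\le q\le2\rho$, such that
\begin{enumerate}
\item each $T_\nu$ is disjoint from the cuts and contains a path to
infinity;
\item $\Theta(T_\nu)\ge\pi/\rho$ for each $\nu$;
\item $f$ is $\tau$-bounded outside $T_1\cup\dots\cup T_q$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $A>0$ with $\log|f|<A(1+|z|^\tau)$ on all the cuts, and let $H$
be the function of Lemma~\ref{lem:majorant} for $\gamma_1$. The function
$v=(\log|f|-AH)^+$ vanishes near the cuts. Extended by zero to
$\gamma_1$, it is continuous and subharmonic in $\C$. Let the $T_\nu$ be
the components of $\{v>0\}$. Then (iii) holds.

If there were no components, $f$ would have order less than $1/2$.
Wiman's theorem would then give $f=a_1=a_2$, which is false. Each
function $v\mathbf 1_{T_\nu}$ is admissible and at most $\log^+|f|$. So
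\eqref{eq:radii} and Lemma~\ref{lem:carleman}(ii) give (ii), and hence
$q\le2\rho$.

By Lemma~\ref{lem:carleman}(i), $v$ is unbounded in each component of
each set $\{v>k\}$. We can therefore choose nested components
$T_\nu=T^0\supset T^1\supset\cdots$ of the sets $\{v>k\}$,
$k=0,1,\ldots$, and points $z_k\in T^k$. Joining $z_k$ to $z_{k+1}$ in
$T^k$ gives a path on which $v\to\infty$. This path tends to infinity,
and (i) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:third}]
We may assume that $\lambda(f)<\infty$. Put
$\rho=\max\{\lambda(f),1/2\}$, fix $\tau\in(\sigma,1/2)$, and write
$d=1/\tau-2$, so that $0<d<1$. Let $T_1,\ldots,T_q$ be as in
Lemma~\ref{lem:tracts}. Choose branches $s_j$ of $\sqrt z$ in
$\C\setminus\gamma_j$ that all agree on $T_1$. Call $i$ and $j$
equivalent if $s_i=s_j$ on every $T_\nu$.

We claim that there are at most $q$ equivalence classes. This is clear
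for $q=1$. For $q\ge2$, choose a simple polygonal path to infinity in
each $T_\nu$. The tails of these paths divide the exterior of a large
disk into $q$ domains, and each $\gamma_j$ eventually stays in one of
them. Suppose that $\gamma_i$ and $\gamma_j$ eventually stay in the same
domain. Its two bounding tails also bound a complementary domain, whose
closure contains all $q$ tails and meets $\gamma_i\cup\gamma_j$ in a
bounded set. By (J), distant points of all $q$ tails can be joined
without meeting $\gamma_i\cup\gamma_j$. Thus $s_i/s_j$ has the same
value on every $T_\nu$, and this value is $1$. The claim follows.

Take a class with $m\ge n/q$ elements. For distinct $i,j$ in this class,
the set $D_{ij}=\{s_i\ne s_j\}$ is disjoint from all the $T_\nu$, so $f$
is $\tau$-bounded on it. By Proposition~\ref{prop:opening},
$\Theta(D_{ij})\ge\pi d$. At a point outside the cuts, the $m$ numbers
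$s_j(z)$ take at most two values. Such a point therefore belongs to at
most $m^2/4$ of the sets $D_{ij}$ with $i<j$. The cuts have zero area,
so integration gives
\[
 \binom m2\pi d\le\frac{m^2}4\left(2\pi-\frac{q\pi}\rho\right).
\]
Hence $2d(1-1/m)\le2-q/\rho$. Since $1/m\le q/n$,
\[
 q\left(\frac1\rho-\frac{2d}n\right)\le2-2d.
\]
The right-hand side is positive and $q\ge1$, so the inequality remains
true with $q$ replaced by $1$. Letting $\tau\downarrow\sigma$, we obtain
\[
 \frac1\rho\le2-\frac{2(n-1)}n\left(\frac1\sigma-2\right)<2.
\]
Thus $\rho=\lambda(f)$, and \eqref{eq:third} is proved.

For $n=2$, define $\rho$ by $1/\rho=4-1/\sigma$. Then \eqref{eq:exact}
holds with $\sigma_1=\sigma_2=\sigma$, and Section~\ref{sec:entire}
supplies a function with equality in \eqref{eq:third}. Its order is less
than $1$ when $\sigma>1/3$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:exact}]
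The implication (ii)$\Rightarrow$(i) is immediate. To prove
(i)$\Rightarrow$(iii), it suffices to consider the first $n\ge2$
asymptotic functions, and we may assume that their cuts meet only at
$0$. The cuts divide the plane into $n$ domains, which we call gaps.

Apply Lemma~\ref{lem:tracts} with some $\tau_0\in(\sigma_n,1/2)$. Call a
gap \emph{wide} if it contains one of the $T_\nu$, and \emph{narrow}
otherwise. There is at least one wide gap, and every wide gap $D$
satisfies $\Theta(D)\ge\pi/\rho$. On the narrow gaps, $f$ is
$\tau_0$-bounded.

\medskip
\noindent\textbf{The opening of a narrow gap.}
Let $D$ be a narrow gap bounded by $\gamma_i$ and $\gamma_j$, and let
$\max\{\sigma_i,\sigma_j\}<\tau<1/2$. By Lemma~\ref{lem:majorant}(ii),
$f$ is $\tau$-bounded on $D$. The set
$\C\setminus(\gamma_i\cup\gamma_j)$ has two components, one of which is
$D$. For a suitable choice of branches, $D=\{s_i\ne s_j\}$.
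Proposition~\ref{prop:opening} therefore gives
\begin{equation}\label{eq:narrow}
 \Theta(D)\ge\frac\pi{\max\{\sigma_i,\sigma_j\}}-2\pi.
\end{equation}

\medskip
\noindent\textbf{The arrangement of the orders.}
The wide gaps divide the cuts, in their cyclic order, into blocks of
consecutive cuts separated only by narrow gaps. There are as many blocks
as wide gaps. If $\gamma_k$ lies between $\gamma_i$ and $\gamma_j$ in a
block, then
\begin{equation}\label{eq:convex}
 \sigma_k\le\max\{\sigma_i,\sigma_j\}.
\end{equation}
Indeed, let $\max\{\sigma_i,\sigma_j\}<\tau<1/2$. Apply
Lemma~\ref{lem:majorant}(ii) to $f$ in the domain that is bounded by
$\gamma_i\cup\gamma_j$ and contains $\gamma_k\setminus\{0\}$. It shows
that $f$, and hence $a_k$, is $\tau$-bounded on $\gamma_k$. The same
lemma, applied to $a_k$ in $\C\setminus\gamma_k$, gives
$\sigma_k\le\tau$.

\medskip
\noindent\textbf{Summation.}
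In each block, mark the cut with the least index. It carries the least
order in its block, and $\gamma_1$ is marked. By \eqref{eq:convex}, the
orders do not decrease as we move away from the marked cut within a
block. Assign to each unmarked cut $\gamma_j$ the adjacent narrow gap on
the side of the marked cut. By \eqref{eq:narrow}, that gap has opening
at least $\pi/\sigma_j-2\pi$. Assign the wide gaps bijectively to the
marked cuts.

Every gap has now been assigned once. Since the gaps are disjoint,
\[
 2\pi\ge\frac\pi\rho+\sum_{j=2}^n
 \min\left\{\frac\pi\rho,\ \frac\pi{\sigma_j}-2\pi\right\}.
\]
This proves \eqref{eq:exact}, and with it Theorem~\ref{thm:exact}.
\end{proof}

\end{document}
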